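\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wei}{\mathfrak{w}}
\newcommand{\MWIS}{\textsc{MWIS}}
\newcommand{\cmso}{$\mathsf{CMSO}_2$}

\title{Finding large sparse induced subgraphs:\\ a dichotomy for all hereditary graph classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many optimization problems ask for a heaviest induced subgraph that has bounded treewidth and satisfies a \cmso{} sentence. Lokshtanov, Pilipczuk, and Rz\k{a}\.zewski showed that all of them can be solved quickly in graphs of small tree-independence number. This is one of several known sufficient conditions for tractability.

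We give a condition that is both necessary and sufficient. Let $\cC$ be any hereditary class. If the $2$-degenerate graphs in $\cC$ have treewidth $n^{o(1)}$, then every problem in the family can be solved on $\cC$ in time $2^{\Oh(n^\delta)}$, for every $\delta>0$. Otherwise one fixed problem in the family requires time $2^{n^{\Omega(1)}}$ on $\cC$, assuming the non-uniform Exponential Time Hypothesis. For classes excluding an induced biclique, the first case occurs exactly when the tree-independence number is $n^{o(1)}$.

The main ingredient is an induced grid theorem with polynomial bounds: a graph of bounded degeneracy and treewidth $n^{\Omega(1)}$ contains one of two obstructions, of order $n^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

An algorithmic meta-theorem solves a whole family of problems on a class of graphs. The model example is the theorem of Courcelle~\cite{Courcelle}: properties definable in the logic \cmso{} can be tested in linear time when the treewidth is bounded. For classes closed under taking subgraphs we also know that treewidth is the right parameter. Kreutzer and Tazari~\cite{KT} and Ganian et al.~\cite{Ganian} proved that, under complexity assumptions and some technical conditions, model checking on such a class is intractable once its treewidth is not polylogarithmic.

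Dense graphs call for \emph{hereditary} classes, which are only required to be closed under deleting vertices. Here a prominent parameter is the \emph{tree-independence number} of Yolov~\cite{Yolov} and of Dallard, Milani\v{c}, and \v{S}torgel~\cite{DMS}. It is the least $k$ for which the graph has a tree decomposition with no $k+1$ pairwise nonadjacent vertices in one bag. The matching family of problems, studied for instance in~\cite{FTV,GLPPR,Lima,BFK}, is indexed by an integer $t\geq1$ and a \cmso{} sentence $\psi$.

\begin{center}
\fbox{\parbox{0.92\textwidth}{$(\tw<t,\psi)$-\MWIS\\[2pt]
\emph{Input:} A graph $G$ and weights $\wei\colon V(G)\to\mathbb{Q}_+$.\\
\emph{Task:} Among the sets $F\subseteq V(G)$ with $\tw(G[F])<t$ and $G[F]\models\psi$, return a heaviest one, or report that there are none.}}
\end{center}

The family includes \textsc{Max Weight Independent Set}, \textsc{Feedback Vertex Set} (by complementation), and \textsc{Longest Induced Path}. Improving on Lima et al.~\cite{Lima}, the following was recently shown.

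\begin{theorem}[Lokshtanov, Pilipczuk, and Rz\k{a}\.zewski~\cite{LPR}]\label{thm:LPR}
For fixed $t$ and $\psi$, there is a $2^{\Oh(k^2)}n^{\Oh(k)}$-time algorithm for $(\tw<t,\psi)$-\MWIS{} on $n$-vertex graphs with tree-independence number at most $k$.
\end{theorem}

Call a function \emph{subpolynomial} if it is $\Oh(n^\delta)$ for every $\delta>0$. By Theorem~\ref{thm:LPR}, on a class of subpolynomial tree-independence number no problem in the family is \textsf{NP}-hard, unless the Exponential Time Hypothesis (ETH) fails. The same holds for some classes of linear tree-independence number, such as graphs with no long induced cycles~\cite{GLPPR}. On the other hand, excluding a grid as an induced minor is not enough, as shown by Bonnet and Chang~\cite{BC}. So where is the boundary?

In this paper we locate it, for all hereditary classes. Recall that a graph is \emph{$d$-degenerate} if each of its nonempty subgraphs has a vertex of degree at most $d$. For a class $\cC$, let
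\[
\tau_\cC(n)\coloneqq\max\{\tw(G) : G\in\cC \text{ is $2$-degenerate and has at most $n$ vertices}\}.
\]
By the \emph{non-uniform ETH} we mean that for some $c>0$ and all large $N$, no circuit of size $2^{cN}$ decides satisfiability of $3$-CNF formulas on $N$ variables.

\begin{theorem}\label{thm:main}
There is a \cmso{} sentence $\psi^\star$ such that for every hereditary class $\cC$ the following holds.
\begin{enumerate}[(a)]
\item If $\tau_\cC$ is subpolynomial, then for all $t$, $\psi$, and $\delta>0$, the $(\tw<t,\psi)$-\MWIS{} problem can be solved on $\cC$ in time $2^{\Oh(n^\delta)}$.
\item Otherwise there is $\delta>0$ such that $(\tw<3,\psi^\star)$-\MWIS{} cannot be solved on $\cC$ in time $2^{\Oh(n^\delta)}$, unless the non-uniform ETH fails.
\end{enumerate}
\end{theorem}

The hard problem does not depend on the class, and its instances carry no labels. The hypothesis is non-uniform, as in~\cite{Ganian}, because the members of an arbitrary class need not be constructible. We also obtain a converse to Theorem~\ref{thm:LPR}.

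\begin{theorem}\label{thm:biclique}
Let $\cC$ be a hereditary class that does not contain all complete bipartite graphs. Then $\tau_\cC$ is subpolynomial if and only if the tree-independence number of $\cC$ is subpolynomial.
\end{theorem}

The difficulty in proving (b) is that we cannot delete edges, and that $\psi^\star$ sees only the solution, whose treewidth is at most $2$. We therefore need induced subgraphs that we understand completely, and their order must be polynomial in $n$. One candidate is a model of the $m\times m$ grid $\boxplus_m$ as an induced minor. The other is as follows.

An \emph{$m$-web} in $G$ consists of a nonempty independent set $U$ of \emph{hubs}, an auxiliary graph $\Gamma$ on $U$ of minimum degree at least $m$, and, for every edge $uu'$ of $\Gamma$, an induced path in $G-U$, called a \emph{link}, with one end adjacent to $u$ and the other to $u'$. We require that
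\begin{enumerate}
\item[(W1)] the links are pairwise disjoint, with no edges between them; and
\item[(W2)] no subpath of a link with at most $60$ vertices is adjacent to two different hubs.
\end{enumerate}
A link may be adjacent to any number of other hubs along its way.

\begin{theorem}\label{thm:structure}
For all $d\geq1$ and $\delta>0$ there is $\eps>0$ such that the following holds for large $n$. Every $d$-degenerate graph with at most $n$ vertices and treewidth at least $n^\delta$ contains $\boxplus_m$ as an induced minor or contains an $m$-web, where $m=\lceil n^\eps\rceil$.
\end{theorem}

Webs cannot be omitted: the graphs of Pohoata and of Davies (see~\cite{BHKM}) are $2$-degenerate, have treewidth $\Theta(\sqrt n)$, and exclude $\boxplus_5$ as an induced minor. Webs are close relatives of the constellations of Chudnovsky, Hajebi, and Spirkl~\cite{CHS}.

The results nearest to Theorem~\ref{thm:structure} concern graphs that exclude a \emph{fixed} grid and a \emph{fixed} biclique as induced minors. Chudnovsky, Codsi, Fischer, and Lokshtanov~\cite{CCFL} proved that they have subpolynomial treewidth if their clique number is bounded, and Chudnovsky, Codsi, E~S, and Lokshtanov~\cite{CCEL} proved that they always have subpolynomial tree-independence number. Obstructions of unbounded order suffice for classes closed under induced minors, where they can be contracted. In a hereditary class they may be far too small, relative to $n$, to carry a reduction.

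Both obstructions in Theorem~\ref{thm:structure} yield $2$-degenerate induced subgraphs of polynomial treewidth. So if $\tau_\cC$ is subpolynomial, then so is the treewidth of the $d$-degenerate members of $\cC$, for every $d$. (With ``bounded'' in place of ``subpolynomial'' this is false, by a construction of Chudnovsky and Trotignon; see~\cite{Bonnet}.) Part (a) then follows from the next theorem.

\begin{theorem}\label{thm:algorithm}
Fix $t$ and $\psi$. Suppose we are given an $n$-vertex graph $G$ and integers $d\geq12$ and $k\geq1$ such that every $d$-degenerate induced subgraph of $G$ has treewidth less than $k$. Then $(\tw<t,\psi)$-\MWIS{} can be solved on $G$ in time $2^{(dk\,n^{1/d}\log n)^{\Oh(1)}}$, where the hidden constant depends only on $t$ and $\psi$.
\end{theorem}

\subsection{Algorithmic consequences}

\paragraph{Classes containing large bicliques.}
To apply Theorem~\ref{thm:main}(a) one only has to look at the $2$-degenerate members of a class, and no decomposition is needed. For example, Niu and Wang~\cite{NW} showed that in graphs with no induced $K_{s,s}$ the tree-independence number is polynomial in the sim-width. As $2$-degenerate graphs are $3$-colorable and have no $K_{3,3}$, part (a) covers every hereditary class of subpolynomial sim-width.

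\paragraph{The source of hardness.}
Suppose that some problem in the family is \textsf{NP}-hard on a hereditary class. Assuming the ETH, case (a) does not hold. Hence, for infinitely many $n$, the class has members on at most $n$ vertices with a grid induced minor or a web of order $n^{\Omega(1)}$. This holds whatever the reduction looks like, and in particular for the dense instances of~\cite{BC}.

\section{Basic notation and tools}

Graphs are finite and simple, and $\log$ has base $2$. We identify paths and induced subgraphs with their vertex sets. Two sets \emph{touch} if they intersect or an edge joins them, and otherwise they are \emph{anticomplete}. For a function $f$ and a set $X$ we write $f(X)=\sum_{x\in X}f(x)$. Throughout, $n\geq2$ is an upper bound on the number of vertices.

\subsection{Treewidth and induced minors}

An \emph{induced minor} of $G$ is obtained by deleting vertices and contracting edges. If $H$ is a minor of $J$, then $H$ is an induced minor of the $1$-subdivision of $J$. We use the following three results.

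\begin{theorem}[Chekuri and Chuzhoy~\cite{CC}]\label{thm:grid}
For some $c_0>0$, every graph of treewidth $w\geq1$ has $\boxplus_{\lfloor w^{c_0}\rfloor}$ as a minor.
\end{theorem}

\begin{theorem}[Bollob\'as and Thomason~\cite{BT}, Koml\'os and Szemer\'edi~\cite{KS}]\label{thm:subdivision}
For some $c_1$, every graph of average degree at least $c_1p^2$ has a subdivision of $K_p$ as a subgraph.
\end{theorem}

\begin{theorem}[Bonnet, Hodor, Korhonen, and Masa\v{r}\'ik~\cite{BHKM}, building on~\cite{Korhonen}]\label{thm:BHKM}
Suppose that $G$ excludes a $p$-vertex planar graph as an induced minor, and that its edges can be colored with $h$ colors so that every monochromatic component has at most $s$ vertices. Then $\tw(G)\leq p^{\Oh(1)}2^{\Oh(h^5+h\log s)}$.
\end{theorem}

The edges of a $d$-degenerate graph split into $d$ forests, and hence into $2d$ star forests. This gives the following.

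\begin{corollary}\label{cor:degree}
For every $d$ there is $e_d\geq1$ such that every $d$-degenerate graph of maximum degree at most $\Delta$ with no $\boxplus_m$ induced minor has treewidth at most $(2m(\Delta+1))^{e_d}$.
\end{corollary}

\subsection{\texorpdfstring{\cmso{}}{CMSO2} and boundaried graphs}\label{sec:logic}

The logic \cmso{} quantifies over vertices, edges, and sets of these, and can test the size of a set modulo a constant. Fix $t$, $\psi$, and a weighted graph $G$. For sets $F,F'\subseteq V(G)$ containing $B$, write $F\equiv_B F'$ if $G[F]$ and $G[F']$, with the vertices of $B$ distinguished, satisfy the same formulas up to a suitable quantifier rank and modulus, which depend only on $t$ and $\psi$. We need only the following standard properties; see~\cite[Section~2]{LPR}.
\begin{itemize}
\item Equivalent sets agree on satisfying $\psi$ and on having treewidth less than $t$.
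\item If $B\subseteq B'$, then $F\equiv_{B'}F'$ implies $F\equiv_BF'$.
\item Let $C_1,C_2$ be anticomplete and disjoint from $B$. If $F_i\equiv_BF_i'$ and $F_i,F_i'\subseteq B\cup C_i$ for $i=1,2$, then $F_1\cup F_2\equiv_BF_1'\cup F_2'$.
\end{itemize}

\begin{lemma}[{\cite[Lemma~3.4]{LPR}}]\label{lem:compress}
Let $|B|\leq\ell$, where $\ell\geq2$, and let $\mathcal F$ be a family of supersets of $B$, each of treewidth less than $t$. In time $(|\mathcal F|n)^{\Oh(1)}$ one can find $\mathcal F'\subseteq\mathcal F$ of size $\ell^{\Oh(\ell)}$ such that each $F\in\mathcal F$ has some $F'\in\mathcal F'$ with $F'\equiv_BF$ and $\wei(F')\geq\wei(F)$.
\end{lemma}

\subsection{Flows}

A \emph{flow} in $G$ is a random induced path $P$ whose first and last vertex are independent and identically distributed. One-vertex paths are allowed. The \emph{load} of a vertex is $c(v)\coloneqq\Pr[v\in P]$. The \emph{congestion} of the flow is $\max_vc(v)$, and its \emph{length} is $\E|P|\geq1$.

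\begin{theorem}[Bourgain~\cite{Bourgain}; see also~\cite{FHL}]\label{thm:bourgain}
For some $c_2\geq1$, every metric space with at most $n$ points has a $1$-Lipschitz real function $f$ with $\E|f(u)-f(v)|\geq\E\,\dist(u,v)/(c_2\log n)$, where $u,v$ are independent uniformly random points.
\end{theorem}

\begin{theorem}[Leighton and Rao~\cite{LR}]\label{thm:LR}
Let $J$ be a graph with at most $N$ vertices, where $N\geq2$, with edge capacities $w$ and a probability distribution $\mu$ on $V(J)$. Let $\phi>0$, and suppose that every cut $(X,Y)$ has capacity at least $\phi\,\mu(X)\mu(Y)$. Then there is a random path in $J$ whose ends are independent with distribution $\mu$, and which uses each edge $e$ with probability $\Oh(\log N)\,w(e)/\phi$.
\end{theorem}

For $h\geq2$, an \emph{$h$-embedding} in $G$ assigns a vertex of $G$ to each vertex of $\boxplus_h$, and to each edge of $\boxplus_h$ a path between the images of its ends. The paths may intersect. The \emph{union} of the embedding is the subgraph induced by all their vertices. A flow defines a random $h$-embedding: draw the images independently from the distribution of the ends, and then draw each path independently from the flow conditioned on its ends. Flows are sampled in a similar way in~\cite{KL}.

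\begin{lemma}\label{lem:embedding}
\begin{enumerate}[(i)]
\item If every vertex lies on at most $a$ paths of an $h$-embedding, then its union has treewidth at least $h/(2a)-1$.
\item Consider at most $n$ vertex sets, each met by a flow with probability at most $q$. Let $j$ be a positive integer with $(h^2q)^j\leq1/(8n)$. Then with probability at least $1/2$, each of these sets meets at most $4j$ paths of the random $h$-embedding.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), take a tree decomposition of the union, of width $w$. In every bag replace each vertex $v$ by the ends of all grid edges whose paths contain $v$. The paths of the edges at one grid vertex have a connected union, so we obtain a tree decomposition of $\boxplus_h$. Hence $2a(w+1)\geq h+1$.

For (ii), split the edges of $\boxplus_h$ into four matchings. The paths of one matching are independent copies of the flow, so the probability that $j$ of them meet a given set is at most $(h^2q)^j$. Take a union bound over the sets and the matchings.
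\end{proof}

\section{Separators}\label{sec:separators}

In this section we look for separators that have a short description and contain few vertices of an unknown sparse solution. We treat $t$ as a constant. For a set $Z$ of $t$ vertices let $T_Z\coloneqq\bigcap_{z\in Z}N[z]$. A \emph{threshold set of order $b$} is given by a sequence of at most $b$ vertices and an integer $r$. It consists of the vertices $v$ for which at least $r$ terms of the sequence lie in $N[v]$. The empty set is a threshold set.

A \emph{$b$-separator} of a connected graph $G$ is a set
\[
S=T_{Z_1}\cup\dots\cup T_{Z_i}\cup D,
\]
where $0\leq i\leq b$ and $D$ is a threshold set of order $b$, such that every component of $G-S$ has at most $(1-1/b)|V(G)|$ vertices. Let $\cZ$ be a family of $t$-element sets. The separator \emph{suits} $\cZ$ if $Z_1,\dots,Z_i\in\cZ$, and every $X\subseteq D$ whose $t$-element subsets all belong to $\cZ$ has size at most $b$.

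The next lemma follows the pattern of flow--separator duality~\cite{FHL}, which was adapted to separators of small cover number or independence number in~\cite{Korchemna,CEL}. The flows we want do not form a convex set, so we use a fixed point in place of linear programming duality.

\begin{lemma}\label{lem:fixedpoint}
For $0<\theta\leq1/2$ there is an integer $b=(\theta^{-1}\log n)^{\Oh(1)}$ such that for every connected graph $G$ with at most $n$ vertices and every family $\cZ$ of $t$-element vertex sets, one of the following holds.
\begin{enumerate}[(A)]
\item There are lengths $\lambda\colon V(G)\to\mathbb R_{>0}$, a flow using only $\lambda$-shortest paths, and an ordering of $V(G)$ by nondecreasing length, such that $c(N^+[v])\leq\theta$ for every $v$. Here $N^+[v]$ consists of $v$ and its later neighbors.
\item $G$ has a $b$-separator that suits $\cZ$.
\end{enumerate}
\end{lemma}
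\begin{proof}
Set
\[
M\coloneqq10c_2\log n,\quad \gamma\coloneqq\frac{\theta}{8M},\quad \sigma\coloneqq\gamma^{t+2},\quad \eps\coloneqq\frac{\sigma}{Mn^2},\quad K\coloneqq\frac{2+2\ln(4/\eps)}{\sigma}.
\]

\emph{Step 1: a fixed point.}
Let $\cY$ be the family of nonempty sets contained in $T_Z$ for some $Z\in\cZ$. An \emph{item} is a vertex or a member of $\cY$. A \emph{price vector} $y$ is a probability distribution on the items. It defines lengths
\[
\lambda(v)\coloneqq\eps+y_v+\sum_{Y\in\cY,\ v\in Y}y_Y\ \leq\ 2.
\]
Say that a set $Y$ is \emph{above} a vertex $p$ if $Y\subseteq N[p]$ and $\lambda(u)\geq\lambda(p)$ for all $u\in Y$.

Consider the pairs $(P,y)$, where $P$ is a flow with uniformly distributed ends and $y$ is a price vector. They form a nonempty polytope. Call a pair \emph{sparse} if some ordering by nondecreasing length satisfies $c(N^+[v])\leq\theta$ for all $v$. Further, with respect to a pair,
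\begin{itemize}
\item a set $Y\in\cY$ is \emph{crowded} if $c(Y)\geq\sigma$ and $Y$ is above some vertex $p_Y$;
\item a vertex $v$ is \emph{crowded} if some set $Y_v$ above $v$ has $c(Y_v)\geq\theta$ and $c(Y_v\cap T_Z)\leq\sigma$ for all $Z\in\cZ$.
\end{itemize}
A pair that is not sparse has a crowded item. Indeed, order the vertices by length and take $p$ with $c(N^+[p])>\theta$. Either $p$ is crowded, or one of the sets $N^+[p]\cap T_Z$ is.

Map $(P,y)$ to the set of all pairs $(P',y')$ such that $P'$ uses only shortest paths for the lengths defined by $y$, and, unless $(P,y)$ is sparse, $y'$ is supported on the items crowded for $(P,y)$. These sets are nonempty and convex. Each of the conditions ``the pair is sparse'', ``a given item is crowded'', and ``a given path is shortest'' defines a finite union of closed sets, so the map has a closed graph. By Kakutani's theorem~\cite{Kakutani} it has a fixed point $(P,y)$. If this pair is sparse, then (A) holds. So assume that $P$ uses only shortest paths and that every item of positive price is crowded.

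Let $L\coloneqq\E\,\lambda(P)=\sum_vc(v)\lambda(v)$. By crowdedness, $L\geq\sigma\sum_Yy_Y$, and $L\geq\theta y_v$ for every $v$. The prices sum to $1$, so $L\geq\sigma/(2n)$.

\smallskip
\emph{Step 2: a level set.}
Give each edge $uv$ the length $(\lambda(u)+\lambda(v))/2$, and apply Theorem~\ref{thm:bourgain} to the resulting metric to get a function $f$. Let $I_v$ be the closed interval of length $\lambda(v)$ centered at $f(v)$. Adjacent vertices have intersecting intervals. For $x\in\mathbb R$, let $g(x)$ be the probability that $x$ lies in the convex hull of $I_u\cup I_v$, for independent uniform vertices $u,v$. This hull has length at least $|f(u)-f(v)|+(\lambda(u)+\lambda(v))/2$, whereas a shortest $u$--$v$ path has $\lambda$-length $\dist(u,v)+(\lambda(u)+\lambda(v))/2$. Hence $\int g\geq10L/M$.

Let $W_x\coloneqq\{u:|f(u)-x|\leq2\lambda(u)\}$, so that $\int c(W_x)\,dx=4L$. For each $Y\in\cY$ of positive price, let
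\[
\omega_Y(x)\coloneqq\frac{y_Y}{\max(\eps,|x-f(p_Y)|)}\quad\text{if }|x-f(p_Y)|\leq4,
\]
and $\omega_Y(x)\coloneqq0$ otherwise. Their sum $\omega$ satisfies $\int\omega=K\sigma\sum_Yy_Y\leq KL$.

The intervals of the vertices with $\lambda(v)\leq2\eps$ have total length at most $2n\eps\leq4L/M$. Outside them the integral of $g$ is at least $6L/M$. So there is a point $x$ outside them with
\begin{equation}\label{eq:level}
c(W_x)+\omega(x)/K<Mg(x)\leq M.
\end{equation}
Let $S_0\coloneqq\{v:x\in I_v\}$. The intervals of a component $C$ of $G-S_0$ all lie on one side of $x$, so $(|C|/|V(G)|)^2\leq1-g(x)$. As $G$ is connected and $g(x)>0$, the set $S_0$ is nonempty. Split it into $S_1\coloneqq\{v\in S_0:y_v=0\}$ and $S_2\coloneqq S_0\setminus S_1$.

Let $v\in S_1$. Then $\sum_{Y\ni v}y_Y=\lambda(v)-\eps\geq\lambda(v)/2$. Each $Y\ni v$ of positive price is above $p_Y$, which gives $|x-f(p_Y)|\leq2\lambda(v)\leq4$. Therefore
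\begin{equation}\label{eq:cover}
\sum_{Y\ni v}\omega_Y(x)\geq1/4 .
\end{equation}
Let $v\in S_2$. Then $v$ is crowded, and $Y_v\subseteq W_x$ because $Y_v$ is above $v$. In either case the left side of~\eqref{eq:level} is at least $\min(1/(4K),\theta)=1/(4K)$. Thus every component of $G-S_0$ has at most $(1-1/(8KM))|V(G)|$ vertices.

\smallskip
\emph{Step 3: covering the level set.}
By \eqref{eq:level} and \eqref{eq:cover}, the set $S_1$ has a fractional cover by members of $\cY$ of total weight at most $4KM$. By greedy rounding~\cite{Lovasz}, it is covered by at most $4KM(1+\ln n)$ sets $T_Z$ with $Z\in\cZ$.

It remains to cover $S_2$ by a threshold set, and we may assume that $S_2\neq\emptyset$. Start with $R=\emptyset$, and add $Y_v$ to $R$ as long as some $v\in S_2$ has $c(Y_v\setminus R)\geq\theta/2$. Since $R\subseteq W_x$, there are at most $2M/\theta$ steps, and in the end $\theta\leq c(R)\leq M$. Let $\nu$ be the distribution on $R$ proportional to $c$. Then
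\[
\nu(N[v])\geq\frac{\theta}{2M}=4\gamma\quad\text{for }v\in S_2,\qquad
\nu(T_Z)\leq\frac{2M\sigma}{\theta^2}<\gamma^t\quad\text{for }Z\in\cZ.
\]
By Hoeffding's inequality, there is a sequence of $\lceil\gamma^{-2}\ln(4n)\rceil$ vertices such that, for every $v$, the fraction of its terms lying in $N[v]$ is within $\gamma$ of $\nu(N[v])$. Let $D$ be the set of vertices for which this fraction is at least $3\gamma$. Then $S_2\subseteq D$, and $\nu(N[v])\geq2\gamma$ for all $v\in D$.

Let $X\subseteq D$ have size at least $t/\gamma$. Draw $u$ from $\nu$ and put $\xi\coloneqq|N[u]\cap X|/|X|$, so that $\E\xi\geq2\gamma$. Given $u$, a uniformly random $t$-element set $Z\subseteq X$ lies in $N[u]$ with probability at least $\max(0,\xi-\gamma)^t$. By convexity, $\E\,\nu(T_Z)\geq\gamma^t$. So some $t$-element subset of $X$ is not in $\cZ$.

All the bounds obtained are $(\theta^{-1}\log n)^{\Oh(1)}$, and (B) follows.
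\end{proof}

\begin{corollary}\label{cor:separator}
Let $d\geq12$ and $k\geq1$. Let $G$ have at most $n$ vertices, and suppose that all its $d$-degenerate induced subgraphs have treewidth less than $k$. Then there is $b=(dk\,n^{1/d}\log n)^{\Oh(1)}$ such that for every connected induced subgraph $C$ of $G$ and every family $\cZ$ of $t$-element subsets of $C$, the graph $C$ has a $b$-separator that suits $\cZ$.
\end{corollary}
\begin{proof}
Let $j\coloneqq\lfloor d/12\rfloor$ and $h\coloneqq8j(k+1)$. Apply Lemma~\ref{lem:fixedpoint} to $C$ with $\theta\coloneqq h^{-2}(8n)^{-1/j}$. It suffices to rule out (A).

Suppose that (A) holds. By Lemma~\ref{lem:embedding}(ii), there is an $h$-embedding made of $\lambda$-shortest paths in which each set $N^+[v]$ meets at most $4j$ paths. As $v\in N^+[v]$, its union has treewidth at least $h/(8j)-1=k$.

A shortest path contains at most three vertices of $N^+[v]$. If it contains $v$, this holds because it is induced. If it avoids $v$ and contains four such vertices, replace the part strictly between the first and the last of them by $v$. This removes two vertices of length at least $\lambda(v)$ and shortens the path, which is impossible. So each vertex has at most $12j\leq d$ later neighbors in the union. The union is thus $d$-degenerate, a contradiction.
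\end{proof}

\section{The algorithm}

We now prove Theorem~\ref{thm:algorithm}. Let $b$ be given by Corollary~\ref{cor:separator}. For disjoint sets $C,B\subseteq V(G)$, call $F$ \emph{feasible} for $(C,B)$ if $B\subseteq F\subseteq B\cup C$ and $\tw(G[F])<t$. We recursively compute families $\mathsf F[C,B]$ of feasible sets with the following property.
\begin{enumerate}
\item[(F)] For every $F$ feasible for $(C,B)$, there is $F'\in\mathsf F[C,B]$ with $F'\equiv_BF$ and $\wei(F')\geq\wei(F)$.
\end{enumerate}
To \emph{reduce} a family means to discard its infeasible members and then apply Lemma~\ref{lem:compress} with boundary $B$.

\subsection{Obtaining the solution}

We test each member of $\mathsf F[V(G),\emptyset]$ against $\psi$ using Courcelle's theorem, and return the heaviest one that passes. By (F), it is optimal, and if no member passes, then there is no solution.

\subsection{Computing the families}

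\paragraph{$C$ is empty.} We reduce the family $\{B\}$.

\paragraph{$C$ is disconnected.} We start with the family $\{B\}$ and process the components $C'$ of $C$ one at a time. For each, we compute $\mathsf F[C',B]$, form all unions of one of its members with a member of the current family, and reduce.

\paragraph{$C$ is connected and nonempty.} For every $b$-separator $S$ of $G[C]$ and every $A\subseteq S$ with $|A|\leq(2t+1)b$, we compute $\mathsf F[C\setminus S,B\cup A]$. We reduce the union of these families.

\subsection{Correctness}

We prove (F) by induction on $|C|$. The first case is trivial, and the second follows from the properties of $\equiv_B$ in Section~\ref{sec:logic}.

Let $C$ be connected and let $F$ be feasible. Let $\cZ$ consist of all $t$-element subsets of $F\cap C$, and take a $b$-separator $S$ of $G[C]$ that suits $\cZ$. Its threshold set contains at most $b$ vertices of $F$. For $Z\in\cZ$ we have $|F\cap T_Z|<2t$, since otherwise $G[F]$ would contain $K_{t,t}$ as a subgraph, which has treewidth $t$. Hence the algorithm tries $S$ together with $A=F\cap S$. The set $F$ is feasible for $(C\setminus S,B\cup A)$, so the recursive call returns some $F'\equiv_{B\cup A}F$ that is at least as heavy. Then $F'\equiv_BF$, and reducing preserves (F).

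\subsection{Running time}

A call on a connected set $C$ leads to $n^{\Oh(b)}$ calls on connected sets, each of size at most $(1-1/b)|C|$. So the recursion has depth $\Oh(b\log n)$ and makes $n^{\Oh(b^2\log n)}$ calls. All boundaries have size at most $\ell=\Oh(b^2\log n)$, and all reduced families have size $\ell^{\Oh(\ell)}$. The total time is $2^{(b\log n)^{\Oh(1)}}$, which proves Theorem~\ref{thm:algorithm}.

\section{Grids and webs}

In this section we prove Theorem~\ref{thm:structure}. We start with a flow of small congestion and consider the vertices that its path often touches. If there are few of them, we find a grid. If there are many, we use them as hubs and use short pieces of the flow as links. This fails only if the pieces touch each other often, and then they carry a much shorter flow.

Hidden constants may depend on $d$ and on the fixed exponents, and $n$ is always large enough. We begin with a simple case of the closure lemma of Drange et al.~\cite{Drange}.

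\begin{lemma}\label{lem:closure}
In a $d$-degenerate graph, every set $X$ is contained in a set $X'$ of size at most $2|X|$, called a \emph{closure} of $X$, such that each vertex outside $X'$ has at most $2d$ neighbors in $X'$.
\end{lemma}
\begin{proof}
Keep adding a vertex with more than $2d$ neighbors in the current set. After $r$ steps the set spans at least $(2d+1)r$ and at most $d(|X|+r)$ edges, so $r\leq|X|$.
\end{proof}

\subsection{Finding a grid}

In the next lemma a vertex may have many neighbors on a single path. We remove them by taking shortcuts, in an order that keeps the congestion bounded.

\begin{lemma}\label{lem:light}
For all $d,a\geq1$ and $\eta>0$ there is $\eps>0$ with the following property. Let $G$ be a $d$-degenerate graph with at most $n$ vertices. Suppose that $G$ has an $h$-embedding with $h\geq n^\eta$ in which every vertex of the union touches at most $a$ paths. Then $G$ has $\boxplus_{\lceil n^\eps\rceil}$ as an induced minor.
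\end{lemma}
\begin{proof}
Let $\eps\coloneqq\eta/(4e_d)$ and $\Delta\coloneqq n^\eps$. Let $B_0$ be the union of the embedding. Given $B_i$, let $B_{i+1}$ be a closure in $G[B_i]$ of the set of vertices of degree more than $\Delta$ in $G[B_i]$. Then $|B_{i+1}|\leq4d|B_i|/\Delta$, so $B_r=\emptyset$ for $r\coloneqq\lceil1/\eps\rceil+1$. Each vertex of $A_i\coloneqq B_i\setminus B_{i+1}$ has at most $\Delta$ neighbors in $B_i$ and at most $2d$ neighbors in $B_{i+1}$.

We modify the embedding in stages $i=r-1,\dots,0$. In stage $i$, for each path $Q$, consider the graph induced by $Q$ and by those vertices of $A_i$ that lie in the current union and touch $Q$. Replace $Q$ by a path in this graph that has the same ends and the fewest vertices. Do this for all paths simultaneously. Note that the union never grows, and that a vertex of $A_i$ can join a new path only in stage $i$.

Let $a_r\coloneqq0$ and $a_i\coloneqq a+2da_{i+1}$. We claim that each $u\in A_i$ touches at most $a_i$ paths at the start of stage $i$, and hence never lies on more than $a_i$ paths. Indeed, a path touching $u$ at that moment either contains a vertex of $N[u]\setminus B_{i+1}$, and so touched $u$ from the beginning, or contains one of the at most $2d$ neighbors of $u$ in $B_{i+1}$. By induction, each such neighbor lies on at most $a_{i+1}$ paths.

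Now let $u\in A_i$ belong to the union just after stage $i$. A path that touched $u$ before this stage is now a shortest path in an induced subgraph containing $u$, so it contains at most three neighbors of $u$. On every other path, all neighbors of $u$ belong to $A_i$. Thus $u$ has at most $3a_i+\Delta$ neighbors in the union, and this remains true afterwards.

The final union has maximum degree at most $\Delta+3a_0$. By Lemma~\ref{lem:embedding}(i) its treewidth is $\Omega(n^\eta)$. If it had no $\boxplus_{\lceil n^\eps\rceil}$ induced minor, Corollary~\ref{cor:degree} would bound its treewidth by $\Oh(n^{2\eps e_d})=\Oh(n^{\eta/2})$.
\end{proof}

The next lemma will give us (W2). Two vertices \emph{clash} on a path $Q$ if both have a neighbor in one subpath of $Q$ with at most $60$ vertices.

\begin{lemma}\label{lem:clash}
Let $G$ have no $\boxplus_m$ induced minor. Let $U$ be an independent set, and let $Q$ be an induced path in $G-U$ whose vertices have at most $2d$ neighbors in $U$ each. Then $\Oh(m^4|U|)$ pairs of vertices of $U$ clash on $Q$.
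\end{lemma}
\begin{proof}
For each clashing pair fix a subpath that witnesses the clash. It has at most $120d$ neighbors in $U$. By taking a uniformly random subset, we find $U'\subseteq U$ such that, for at least a $2^{-120d}$ fraction of the pairs, the neighbors of the witness in $U'$ are exactly the two vertices of the pair. These witnesses are distinct. As $Q$ is induced, each touches fewer than $10^4$ others, so a $10^{-4}$ fraction of them are pairwise anticomplete. The corresponding pairs form a graph $J$ on $U'$ whose $1$-subdivision is an induced minor of $G$. So $J$ has no $K_{m^2}$ minor, and by Theorem~\ref{thm:subdivision} it has $\Oh(m^4|U|)$ edges.
\end{proof}

\subsection{Finding a web or a shorter flow}

\begin{lemma}\label{lem:step}
For all $d\geq1$ and $0<\gamma\leq1/10$ there is $\eps>0$ with the following property. Let $G$ be a $d$-degenerate graph with at most $n$ vertices that has no $\boxplus_m$ induced minor and no $m$-web, where $m=\lceil n^\eps\rceil$. If $G$ has a flow of congestion $\kappa\leq n^{-9\gamma}$ and length $\ell$, then it has a flow of congestion at most $\kappa n^{\gamma^2/2}$ and length at most $\ell n^{-\gamma}$.
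\end{lemma}
\begin{proof}
Let $\eta\coloneqq\gamma^2/10$, $q\coloneqq n^{-\eta}$, and $j\coloneqq\lceil4/\eta\rceil$. Choose $\eps\leq\eta$ no larger than the value given by Lemma~\ref{lem:light} for $d$, $4j$, and $\eta/4$.

Let $P$ be the given flow. Prescribing the loads and the joint distribution of the ends amounts to at most $n^2+n$ linear equations. Passing to a basic solution, we may assume that $P$ takes at most $n^2+n$ values.

\smallskip
\emph{Step 1: choosing the hubs.}
Let $H$ be the set of vertices that $P$ touches with probability at least $q$. Suppose that $|H|\leq n^{6\gamma}$, and take a random $h$-embedding with $h\coloneqq\lceil n^{\eta/4}\rceil$. It meets $H$ with probability at most $2h^2|H|\kappa=o(1)$. Since $(h^2q)^j=\Oh(n^{-2})$, Lemma~\ref{lem:embedding}(ii) shows that with probability at least $1/2$ every vertex outside $H$ touches at most $4j$ paths. Then Lemma~\ref{lem:light} gives a $\boxplus_m$ induced minor, a contradiction.

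So $|H|>n^{6\gamma}$, and by degeneracy $H$ contains an independent set $U_0$ of size $\lceil n^{5\gamma}\rceil$. Fix a closure $U_0'$ of $U_0$. The path $P$ meets it with probability at most $2|U_0|\kappa=o(q)$. Let $U$ be a random subset of $U_0$ of size $N\coloneqq\lceil n^{2\gamma}\rceil$. By Lemma~\ref{lem:clash}, for each induced path avoiding $U_0'$, the probability that two vertices of $U$ clash on it is
\[
\Oh\bigl(m^4|U_0|\cdot N^2/|U_0|^2\bigr)=\Oh(n^{4\eta-\gamma})=o(q).
\]
Call $P$ \emph{good} if it avoids $U_0'$ and no two vertices of $U$ clash on it. Fix $U$ so that $P$ is good with probability at least $1-q/2$, and call its elements hubs. For each hub, with probability at least $q/2$ the path $P$ is good and contains a neighbor of that hub.

\smallskip
\emph{Step 2: candidates for links.}
Let $s\coloneqq\lceil80m/q\rceil=\Oh(n^{2\eta})$ and $\ell_1\coloneqq8s\ell/(qN)$. If $P$ is good, list the hubs adjacent to $P$ in the order of their first neighbors along $P$. These first neighbors are distinct, as there are no clashes. Cut the list into consecutive groups of $s$ hubs, and discard an incomplete last group. Each group spans the subpath of $P$ between the first neighbors of its first and last hub. These subpaths are disjoint. Call a group \emph{short} if its subpath has at most $\ell_1$ vertices. If $P$ is not good, there are no groups.

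The expected number of groups is at least $qN/(2s)-1$, and the expected number of groups that are not short is at most $\ell/\ell_1=qN/(8s)$. As $qN/s$ tends to infinity, the expected number of short groups is at least $qN/(4s)$.

From each short group choose a uniformly random pair of hubs, and produce the subpath of $P$ between their first neighbors. Let $z(Q)$ be the probability that the path $Q$ is produced, and let $\cQ$ be the set of paths with $z(Q)>0$. Then $|\cQ|=n^{\Oh(1)}$. Each $Q\in\cQ$ has at most $\ell_1$ vertices, satisfies (W2), and determines its pair of hubs through its two ends. Moreover:
\begin{enumerate}
\item[(Q1)] $qN/(4s)\leq z(\cQ)\leq n$;
\item[(Q2)] the paths with a given pair of hubs have total weight at most $1/\binom s2\leq4/s^2$;
\item[(Q3)] the paths containing a given vertex have total weight at most $\kappa$.
\end{enumerate}
For $\cY\subseteq\cQ$, let $e(\cY)$ be the sum of $z(Q)z(Q')$ over all ordered pairs of touching paths $Q,Q'\in\cY$, including the pairs with $Q=Q'$.

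\smallskip
\emph{Step 3: if the candidates rarely touch, there is a web.}
Suppose that $e(\cQ)\leq z(\cQ)/s^2$. Select each $Q\in\cQ$ independently with probability $\xi z(Q)$, where $\xi\coloneqq s^2/10$. This probability is less than $1$ by (Q2). In expectation we select $\xi z(\cQ)$ paths. The expected number of pairs of distinct selected paths that touch or have the same pair of hubs is at most $\xi^2\cdot5z(\cQ)/s^2=\xi z(\cQ)/2$.

Delete one path from each such pair. For some outcome, at least $\xi z(\cQ)/2\geq sqN/80\geq mN$ paths remain. They are pairwise anticomplete and define a simple graph on $U$ with at least $m|U|$ edges. This graph has a subgraph of minimum degree at least $m$, which gives an $m$-web. So in fact $e(\cQ)>z(\cQ)/s^2$.

\smallskip
\emph{Step 4: the shorter flow.}
We extract an expander by the usual device of maximizing a perturbed density; compare~\cite{KS}. Let $\beta\coloneqq1/\log n$, and choose a nonempty $\cY\subseteq\cQ$ maximizing $e(\cY)/z(\cY)^{1+\beta}$. By (Q1), the maximum is at least $1/(2s^2)$. Since $e(\cY)\leq z(\cY)^2$, we get $z(\cY)\geq(2s^2)^{-2}\geq1/n$. Thus $z(\cY)^\beta\geq1/2$, and
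\begin{equation}\label{eq:density}
\frac1{z(\cY)}\leq\frac{z(\cY)}{e(\cY)}\leq4s^2.
\end{equation}
Let $J$ be the graph on $\cY$ in which distinct touching paths $Q,Q'$ are joined by an edge of capacity $z(Q)z(Q')/e(\cY)$, and let $\mu\coloneqq z/z(\cY)$. By the choice of $\cY$, a cut whose smaller side has measure $x\leq1/2$ has capacity at least
\[
\tfrac12\bigl(1-x^{1+\beta}-(1-x)^{1+\beta}\bigr)\geq\tfrac12x(1-2^{-\beta})\geq\beta x/4.
\]
Theorem~\ref{thm:LR} gives a random path $\Pi$ in $J$ with independent $\mu$-distributed ends, which uses each edge with probability $\Oh(\log^2n)$ times its capacity. The capacities sum to at most $1$, so $\E|\Pi|=\Oh(\log^2n)$. By~\eqref{eq:density},
\[
\Pr[Q\in\Pi]\leq\mu(Q)+\Oh(\log^2n)\frac{z(Q)z(\cY)}{e(\cY)}=\Oh(s^2\log^2n)\,z(Q).
\]
Fix a root vertex on each $Q\in\cY$. The members of $\Pi$ have a connected union in $G$. In this union take an induced path between the roots of the first and the last member. This is a flow in $G$. By (Q3), its congestion is $\Oh(s^2\log^2n)\,\kappa\leq n^{5\eta}\kappa$. Its length is $\Oh(\ell_1\log^2n)=\Oh(\ell n^{3\eta-2\gamma}\log^2n)\leq\ell n^{-\gamma}$.
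\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\gamma\coloneqq\min(c_0\delta/11,1/10)$, and take $\eps$ from Lemma~\ref{lem:step}. By Theorem~\ref{thm:grid}, the graph has a $\boxplus_g$ minor with $g=\lfloor n^{c_0\delta}\rfloor$. Fix a root in each branch set on the diagonal. For independent uniform $i,j\in\{1,\dots,g\}$, join the $i$th root to the $j$th by an induced path within the branch sets of row $i$ and column $j$. This flow has congestion at most $2/g\leq n^{-10\gamma}$ and length at most $n$.

If neither obstruction is present, apply Lemma~\ref{lem:step} repeatedly, $\lfloor1/\gamma\rfloor+1$ times in all. This is allowed, because the congestion grows by a total factor of at most $n^\gamma$. The last flow has length less than $1$, which is impossible.
\end{proof}

\section{The lower bound}

Call a vertex of a graph \emph{big} if its degree is at least $7$. A \emph{piece} is a component of the graph that remains after deleting all big vertices. The sentence $\psi^\star$ says that either the graph is a cycle, or
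\begin{itemize}
\item it has a big vertex;
\item every piece has $3$, $4$, $6$, or $8$ vertices; and
\item every big vertex is adjacent to exactly one or exactly four pieces with $3$ vertices.
\end{itemize}
The first alternative is meant for grids, and the second for webs.

\subsection{Cleaning the obstructions}

Let $H$ be a connected graph of maximum degree at most $3$, with at least one edge. A \emph{frame} of $H$ is a graph made of pairwise anticomplete connected sets $R_v$, for $v\in V(H)$, and further vertices $x_e$, for $e\in E(H)$, such that $x_{uv}$ has exactly two neighbors, one in $R_u$ and one in $R_v$.

\begin{lemma}\label{lem:frame}
For some $c_3>0$ the following holds. If $G$ has $\boxplus_m$ as an induced minor, and $H$ as above is planar with at most $c_3m$ vertices, then some induced subgraph of $G$ is a $2$-degenerate frame of $H$ of maximum degree at most $6$. Given the model of $\boxplus_m$, it can be found in polynomial time.
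\end{lemma}
\begin{proof}
Let $H'$ be $H$ with every edge subdivided three times. An orthogonal drawing~\cite{TT} exhibits $H'$ as a minor of $\boxplus_r$ with $r=\Oh(|V(H)|)$. The $1$-subdivision of $\boxplus_r$ is an induced subgraph of $\boxplus_{2r}$, so $H'$ is an induced minor of $G$.

Let $R_v$ be the branch set of $v\in V(H)$. For each edge $uv$, take a shortest path from $R_u$ to $R_v$ through the three branch sets of that edge. It has at least three inner vertices. Let $x_{uv}$ be the second of them, add the first to $R_u$, and add the others to $R_v$. This gives a frame.

Each $R_v$ has at most three \emph{terminals}, that is, neighbors of the vertices $x_e$. Shrink $R_v$ to a shortest path $Q$ between two terminals (equal if there is only one), together with a shortest path from the third terminal, if any, to $Q$. At most one vertex of $R_v\setminus Q$ has neighbors on $Q$, and it has at most three. So the maximum degree is at most $6$. Each $R_v$ is now a forest plus at most one vertex, and each $x_e$ has degree $2$, so the frame is $2$-degenerate.
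\end{proof}

\begin{lemma}\label{lem:two}
If $G$ has a $\boxplus_m$ induced minor or an $m$-web, then $G$ has a $2$-degenerate induced subgraph of treewidth $\Omega(\sqrt m)$.
\end{lemma}
\begin{proof}
In the first case, apply Lemma~\ref{lem:frame} to a wall with $\Theta(m)$ vertices. The wall is a minor of its frame.

In the second case, take all hubs and links. They contain a subdivision of $\Gamma$, so the treewidth is at least $m$. By (W2), each vertex of a link is adjacent to at most one hub, and some vertex of each link is adjacent to none. Delete that vertex, then the rest of the link from there outwards, and finally delete the hubs. Each vertex has degree at most $2$ when it is deleted.
\end{proof}

\subsection{The reductions}

\begin{lemma}\label{lem:reduction}
For some $c_4>0$ and all large $m$ the following holds. Let $G$ have at most $n$ vertices and contain a $\boxplus_m$ induced minor or an $m$-web. Given advice of size $n^{\Oh(1)}$ depending only on $G$ and $m$, one can transform in polynomial time any $3$-CNF formula on at most $m^{c_4}$ variables into a weighted induced subgraph $G'$ of $G$ and a number $W$, so that the formula is satisfiable if and only if $(\tw<3,\psi^\star)$-\MWIS{} on $G'$ has a solution of weight at least $W$.
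\end{lemma}
\begin{proof}
\emph{Grids.}
Reduce the formula to an instance $H$ of \textsc{Hamiltonian Cycle} in connected planar cubic graphs~\cite{GJT}. Let $G'$ be the frame of $H$ given by Lemma~\ref{lem:frame}. Give the vertices $x_e$ weight $n+1$ and all other vertices weight $1$, and set $W\coloneqq(n+1)|V(H)|$.

No vertex of $G'$ has degree $7$ or more, so the solutions are exactly the induced cycles. An induced cycle has weight at least $W$ if and only if it contains at least $|V(H)|$ vertices $x_e$. The corresponding edges form a closed trail in $H$. As $H$ is cubic, this trail is a Hamiltonian cycle. Conversely, a Hamiltonian cycle of $H$ gives an induced cycle of weight at least $W$, by joining its vertices $x_e$ with shortest paths inside the sets $R_v$.

\smallskip
\emph{Webs: an orientation problem.}
Reduce the formula to an instance of \textsc{Exact Cover by 3-Sets} in which each element lies in at least one and at most three sets~\cite{GJ}. Let $H$ be its incidence graph, with a loop added at each set. Let $H'$ be any simple graph that is a subdivision of $H$. Call an orientation of $H'$ \emph{valid} if every in-degree is $1$ or $4$.

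In a valid orientation each subdivided edge is directed consistently, so each loop contributes exactly $1$ to the in-degree of its set. Hence a set sends out all three of its incidence edges or none of them, while an element receives exactly one. Thus valid orientations give exact covers, and conversely every exact cover gives a valid orientation.

\smallskip
\emph{Webs: the construction.}
For each hub reserve seven edges of $\Gamma$ incident with it. The unreserved edges form a graph of average degree at least $m-14$. By Theorem~\ref{thm:subdivision}, it contains a subdivision of a clique on $\Omega(\sqrt m)$ vertices, which we include in the advice. Inside it we find a subdivision $H'$ of $H$.

Let $G'$ be induced by the hubs of $H'$, the links of $H'$, and seven \emph{tails} for each hub $u$ of $H'$. A tail consists of the first four vertices, counted from the end at $u$, of a link reserved for $u$. By (W2), every link has more than $60$ vertices. So the tails and the links of $H'$ are pairwise anticomplete, and each of their vertices has degree at most $3$ in $G'$.

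Cut each link of $H'$ into consecutive subpaths that alternate between \emph{cores} and \emph{gaps}, starting and ending with a core. Each gap has $2$ vertices, the two \emph{end cores} have $3$ vertices, and every \emph{inner core} has $5$ or $7$ vertices. This is possible, with at least one inner core, since every integer above $60$ has the form $8+7i+9j$ with $i,j\geq0$. By (W2), an end core is adjacent only to the hub at its own end. Give the gap vertices weight $1$ and all other vertices weight $n+1$. Let $W$ be the total weight of the non-gap vertices plus the number of gaps.

\smallskip
\emph{Webs: correctness.}
Given a valid orientation, let $F$ consist of all non-gap vertices and, from each gap, the vertex farther from the head of its link. The big vertices of $G'[F]$ are exactly the hubs. On each link, the end core at the head is a piece with $3$ vertices, and all other pieces have $4$, $6$, or $8$ vertices. The tails are pieces with $4$ vertices. So $G'[F]\models\psi^\star$ and $\wei(F)=W$. By (W2), each piece is a path adjacent to at most one hub. Hence each component of $G'[F]$ is a forest plus at most one vertex, and has treewidth at most $2$.

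Conversely, let $F$ be a solution of weight at least $W$. It contains all non-gap vertices. So $G'[F]$ is not a cycle, and its big vertices are exactly the hubs. No gap lies entirely in $F$, as this would create a piece with at least $10$ vertices. Hence $F$ contains exactly one vertex of each gap, and this vertex extends one of the two neighboring cores. By the allowed sizes of pieces, each inner core is extended exactly once, and each end core at most once. A link has one more gap than it has inner cores, so exactly one of its end cores remains a piece with $3$ vertices. Orient the link towards that end. There are no other pieces with $3$ vertices, so $\psi^\star$ says that this orientation is valid.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\tau_\cC$ is subpolynomial, and fix $d\geq12$. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:two}, the following holds for all large $n$:
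\begin{equation}\label{eq:promise}
\text{every $d$-degenerate graph in $\cC$ with at most $n$ vertices has treewidth less than $n^{1/d}$.}
\end{equation}
Apply Theorem~\ref{thm:algorithm} with $k=\lceil n^{1/d}\rceil$, and use brute force for small $n$. The running time is $2^{(dn^{2/d}\log n)^{\Oh(1)}}$, where the hidden constant does not depend on $d$. Choosing $d$ large enough gives (a).

Now suppose that $\tau_\cC$ is not subpolynomial. By Theorem~\ref{thm:structure}, for some $\eps>0$ and infinitely many $n$, a graph in $\cC$ with at most $n$ vertices contains an obstruction of order $m\geq n^\eps$. Let $N\coloneqq\lfloor n^{c_4\eps}\rfloor$ and $\delta\coloneqq c_4\eps/2$. The graphs produced by Lemma~\ref{lem:reduction} belong to $\cC$. So an algorithm with running time $2^{\Oh(n^\delta)}$ on $\cC$, together with the advice, gives circuits of size $2^{\Oh(\sqrt N)}$ for $3$-CNF formulas on $N$ variables, for infinitely many $N$. This contradicts the non-uniform ETH and proves (b).
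\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biclique}]
A $2$-degenerate graph is $3$-colorable, so its treewidth is less than three times its tree-independence number. This gives one implication.

For the other, choose $t\geq2$ with $K_{t,t}\notin\cC$, and suppose that $\tau_\cC$ is subpolynomial. Fix $d\geq12$, and let $G\in\cC$ have $n$ vertices, with $n$ large. By~\eqref{eq:promise}, Corollary~\ref{cor:separator} applies with $b=(dn^{2/d}\log n)^{\Oh(1)}$. In any connected induced subgraph, let $\cZ$ be the family of independent sets of size $t$. Each $T_Z$ with $Z\in\cZ$ has independence number less than $t$. So a $b$-separator that suits $\cZ$ has independence number at most $tb$.

Remove such a separator and recurse into the components. Give each node of the recursion the union of the separators chosen at that node and at its ancestors. This is a tree decomposition. Its depth is $\Oh(b\log n)$, so its bags have independence number $\Oh(b^2\log n)$. As $d$ is arbitrary, the tree-independence number of $\cC$ is subpolynomial.
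\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} separates running times $2^{n^{o(1)}}$ from running times $2^{n^{\Omega(1)}}$. It does not locate the boundary of quasipolynomial time. Theorem~\ref{thm:algorithm} gives a quasipolynomial algorithm whenever the induced subgraphs of logarithmic degeneracy have polylogarithmic treewidth, but we do not know whether this condition is necessary. Our proof of Theorem~\ref{thm:structure} uses in an essential way that the treewidth is polynomial in $n$.

The dichotomy also concerns the family of problems as a whole. A particular problem may remain easy in case (b), as \textsc{Max Weight Independent Set} does on bipartite graphs. It would be interesting to know which natural problems are hard on both grids and webs. Every such problem in the family obeys the dichotomy on its own.

\begin{thebibliography}{99}\small
\bibitem{BFK} H. L. Bodlaender, F. V. Fomin, T. Korhonen. Finding sparse induced subgraphs on graphs of bounded induced matching treewidth. arXiv:2507.07975.
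\bibitem{BT} B. Bollob\'as, A. Thomason. Proof of a conjecture of Mader, Erd\H{o}s and Hajnal on topological complete subgraphs. \emph{European J. Combin.} 19, 1998.
\bibitem{Bonnet} \'E. Bonnet. Sparse induced subgraphs of large treewidth. arXiv:2405.13797.
\bibitem{BC} \'E. Bonnet, Y. Chang. Max Independent Set remains NP-hard when excluding a planar induced minor (and more). arXiv:2609.11285.
\bibitem{BHKM} \'E. Bonnet, J. Hodor, T. Korhonen, T. Masa\v{r}\'ik. Treewidth is polynomial in maximum degree on weakly sparse graphs excluding a planar induced minor. arXiv:2312.07962.
\bibitem{Bourgain} J. Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel J. Math.} 52, 1985.
\bibitem{CC} C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM} 63, 2016.
\bibitem{CCEL} M. Chudnovsky, J. Codsi, A. E S, D. Lokshtanov. Induced-minor-closed classes have linear, square-root, or sub-polynomial tree-independence. arXiv:2607.12090.
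\bibitem{CCFL} M. Chudnovsky, J. Codsi, D. Fischer, D. Lokshtanov. Induced minors and subpolynomial treewidth. arXiv:2512.18835.
\bibitem{CEL} M. Chudnovsky, A. E S, D. Lokshtanov. (Treewidth, clique)-boundedness and poly-logarithmic tree-independence. arXiv preprint, 2025.
\bibitem{CHS} M. Chudnovsky, S. Hajebi, S. Spirkl. Induced subgraphs and tree decompositions XVI. Complete bipartite induced minors. arXiv:2410.16495.
\bibitem{Courcelle} B. Courcelle. The monadic second-order logic of graphs. I. \emph{Inform. and Comput.} 85, 1990.
\bibitem{DMS} C. Dallard, M. Milani\v{c}, K. \v{S}torgel. Treewidth versus clique number. II. Tree-independence number. \emph{J. Combin. Theory Ser. B} 164, 2024.
\bibitem{Drange} P. G. Drange et al. Kernelization and sparseness: the case of Dominating Set. STACS 2016.
\bibitem{FHL} U. Feige, M. Hajiaghayi, J. R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38, 2008.
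\bibitem{FTV} F. V. Fomin, I. Todinca, Y. Villanger. Large induced subgraphs via triangulations and CMSO. \emph{SIAM J. Comput.} 44, 2015.
\bibitem{Ganian} R. Ganian, P. Hlin\v{e}n\'y, A. Langer, J. Obdr\v{z}\'alek, P. Rossmanith, S. Sikdar. Lower bounds on the complexity of MSO$_1$ model-checking. arXiv:1109.5804.
\bibitem{GJ} M. R. Garey, D. S. Johnson. \emph{Computers and Intractability}. Freeman, 1979.
\bibitem{GJT} M. R. Garey, D. S. Johnson, R. E. Tarjan. The planar Hamiltonian circuit problem is NP-complete. \emph{SIAM J. Comput.} 5, 1976.
\bibitem{GLPPR} P. Gartland, D. Lokshtanov, Ma. Pilipczuk, Mi. Pilipczuk, P. Rz\k{a}\.zewski. Finding large induced sparse subgraphs in $C_{>t}$-free graphs in quasipolynomial time. STOC 2021.
\bibitem{Kakutani} S. Kakutani. A generalization of Brouwer's fixed point theorem. \emph{Duke Math. J.} 8, 1941.
\bibitem{KS} J. Koml\'os, E. Szemer\'edi. Topological cliques in graphs II. \emph{Combin. Probab. Comput.} 5, 1996.
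\bibitem{Korchemna} V. Korchemna, D. Lokshtanov, S. Saurabh, V. Surianarayanan, J. Xue. Efficient approximation of fractional hypertree width. FOCS 2024.
\bibitem{Korhonen} T. Korhonen. Grid induced minor theorem in graphs of small degree. \emph{J. Combin. Theory Ser. B} 160, 2023.
\bibitem{KL} T. Korhonen, D. Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. SODA 2024.
\bibitem{KT} S. Kreutzer, S. Tazari. Lower bounds for the complexity of monadic second-order logic. LICS 2010.
\bibitem{LR} T. Leighton, S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM} 46, 1999.
\bibitem{Lima} P. T. Lima, M. Milani\v{c}, P. Mur\v{s}i\v{c}, K. Okrasa, P. Rz\k{a}\.zewski, K. \v{S}torgel. Tree decompositions meet induced matchings: beyond Max Weight Independent Set. ESA 2024.
\bibitem{LPR} D. Lokshtanov, Mi. Pilipczuk, P. Rz\k{a}\.zewski. Finding large sparse induced subgraphs in graphs of small (but not very small) tree-independence number. arXiv:2601.15861.
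\bibitem{Lovasz} L. Lov\'asz. On the ratio of optimal integral and fractional covers. \emph{Discrete Math.} 13, 1975.
\bibitem{NW} M. Niu, X. Wang. Sim-width, induced matching treewidth, and tree-independence number in induced $K_{t,t}$-free graphs. arXiv:2609.18648.
\bibitem{TT} R. Tamassia, I. G. Tollis. Planar grid embedding in linear time. \emph{IEEE Trans. Circuits Syst.} 36, 1989.
\bibitem{Yolov} N. Yolov. Minor-matching hypertree width. SODA 2018.
\end{thebibliography}
\end{document}
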